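\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{bsp}{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\TT}{\mathbb T}
\newcommand{\OO}{\mathbb O}
\newcommand{\one}{\mathbf 1}
\newcommand{\LL}{\mathbf L}
\newcommand{\hh}{\mathsf h}
\newcommand{\g}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\Gi}{G^{irr}}
\newcommand{\Gr}{\mathrm{Gr}}
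\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Ver}{Ver}
\DeclareMathOperator{\rad}{rad}

\begin{document}

\title[Semisimplification for quantum groups]{On irreducible representations of quantum groups and their semisimplified tensor category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $U$ be Lusztig's quantum group of a simple Lie algebra at a root of unity of order $\ell>h$, with $\ell$ prime to $6$ and to the index of connection. We determine the semisimplification of the tensor category generated by all irreducible $U$-modules. It is the product of the Verlinde category with the representation category of a connected semisimple group $\Gi$. This group does not depend on $\ell$ and is given by explicit operators on the intersection cohomology of affine Schubert varieties. For $\mathfrak{sl}_4$ it is $SL(4)\times SL(3)\times SL(2)\times Sp(6)\times SO(11)$.
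\end{abstract}

\maketitle

\section{Introduction}

In a non-semisimple tensor category one can rarely decompose a tensor product of irreducible objects. A more accessible problem is to find the summands of nonzero dimension. They are governed by the semisimplification, the quotient by the ideal $\cN$ of negligible morphisms. Heidersdorf \cite{He} computed this quotient for the supergroup $GL(m|1)$ and showed that for $GL(m|n)$ it leads in general to a wild problem. He proposed to determine instead the part generated by the irreducible representations, and he singled out the connectedness of the resulting Tannaka group as the main obstacle. For $GL(n|n)$ this program was pursued by Heidersdorf and Weissauer \cite{HW}.

We solve this problem for the first example of a semisimplification mentioned in \cite{He}, the quantum group $U=U_q(\g)$ at a root of unity. Here the quotient of the category of tilting modules is the Verlinde category $\Ver$ \cite{AP}. It sees only the irreducible modules in the fundamental alcove. Beyond that alcove, Bowman, Doty and Martin \cite{BDM} decomposed products of two irreducible modules in the parallel case of $SL(3)$ in characteristic $p$. In all types Gruber \cite{Gr1} reduced the problem to the principal block by means of the Verlinde coefficients. In \cite{Gr2} he found one distinguished summand in each product of two irreducible modules of this block and described it in types $A_1$ and $A_2$. To our knowledge no description of the remaining summands or of the Tannaka group was known in general.

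\medskip
Let $G$ be the simply connected group with Lie algebra $\g$. A regular dominant weight is uniquely of the form $x\cdot\lambda$, with $\lambda$ in the fundamental alcove and $x$ in the affine Weyl group. The element $x$ labels a Schubert variety $\Gr_x$ in the affine Grassmannian $\Gr$ of the dual root system. We put
\[ V_x=IH^*(\Gr_x), \]
graded symmetrically around $0$. The primitive elements of the Hopf algebra $H^*(\Gr)$ form the centralizer $\fa\subset\g$ of a principal nilpotent $e$, and $e$ is an ample class \cite{Gi}. By the hard Lefschetz theorem the principal triple $(e,\mathbf h,f)$ acts on $V_x$, with $\mathbf h$ acting by the degree. Let
\[ \g^{irr}\subset\g\oplus\bigoplus_y\mathfrak{gl}(V_y) \]
be the Lie algebra generated by $\fa$ and $f$, where $y$ runs through the finitely many restricted alcoves. Let $\Gi\subset G\times\prod_yGL(V_y)$ be the corresponding connected group and $\epsilon=\exp(\pi i\mathbf h)$. Finally let $\cC$ be the category of direct summands of sums of tensor products of irreducible $U$-modules.

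\begin{thm}[Theorem \ref{thm:main}]
The group $\Gi$ is semisimple and every $V_x$ is an irreducible representation of it. There is an equivalence of braided tensor categories
\[ \cC/\cN\ \simeq\ \Ver\boxtimes\Rep(\Gi,\epsilon) \]
which sends $L(x\cdot\lambda)$ to $L(\lambda)\boxtimes V_x$ and the irreducible modules of singular highest weight to zero.
\end{thm}

This classifies the non-negligible summands in tensor products of any number of irreducible modules, and it gives their multiplicities. It also shows that there is no torsion outside the Verlinde category (Corollary \ref{cor}).

The role of the Duflo--Serganova functor in \cite{He} is played by the fibre $F(M)$ at $e$ of the cohomology of the small quantum group with coefficients in $M$. It is a graded $\fa$-module, and $F(L(x\cdot0))=V_x$ by \cite{ABG}. Most of the article is devoted to the following statement.

\begin{thm}[Theorem \ref{thm:full}]
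The tensor functor $F$ is full on tensor products of irreducible modules of the principal block.
\end{thm}

We have to extend a section from the regular orbit to the whole nilpotent cone. There are two steps. In Section \ref{sec:weights} we place the tensor factors at distinct points of a projective line and apply Deligne's weight estimates to the factorizable sheaves of \cite{BFS}. This shows that every tensor product of irreducible modules has a linear minimal tilting complex, so the only obstruction lies on the subregular orbit. In Section \ref{sec:subreg} a trace argument removes this obstruction.

Purity of the same sheaves was used in \cite{BFS} to study conformal blocks, and Belkale and Fakhruddin \cite{BF} have conjectured a relation between such weights and tilting modules. The Lie algebra $\g^{irr}$ is a variant of a construction of Looijenga and Lunts \cite{LL}.

The theorem gives $\Gi$ by generators in every type. We identify its simple factors only in examples. We do not treat even roots of unity or algebraic groups in characteristic $p$.

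\section{Preliminaries}

\textit{Quantum groups.} We work over $\C$. Let $\g$ be simple, with weight lattice $X$, root lattice $Q$ and Coxeter number $h$, and let $\TT\subset G$ be a maximal torus. Throughout, $q$ is a primitive $\ell$-th root of unity, where $\ell>h$ is prime to $6|X/Q|$. We write $\fu\subset U$ for the small quantum group, $\Rep U$ for the ribbon category of finite-dimensional modules of type $1$, and $V^{[1]}$ for the Frobenius pullback of a $G$-module $V$. For the standard facts below see \cite{AJS}, \cite{APW} and \cite[II.C, II.E, II.H]{Ja}.

Let $C$ be the set of weights in the open fundamental alcove, and $\Rep_\lambda$ the linkage class of $\lambda$. If $x\cdot0$ is dominant, $L_x$ and $T_x$ denote the irreducible and the indecomposable tilting module of this highest weight. The derived category of $\Rep U$ is the homotopy category of tilting modules. The non-negligible indecomposable tilting modules are the $L(\lambda)$ with $\lambda\in C$. The negligible ones form a tensor ideal.

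\medskip
\textit{Translation.} For a simple reflection $s$ choose a weight $\mu$ lying only on the $s$-wall, and put $\theta_s=T_\mu^0T_0^\mu$. The functor $T_0^\mu$ preserves semisimplicity. For $x\ne1$ the module $T_x$ is a summand of some $\theta_sT_{xs}$ with $xs<x$. In particular $T_x\in\cC$.

Since $\ell$ is prime to $|X/Q|$, distinct linkage classes with weights in the same coset of $Q$ lie in distinct blocks of $\fu$. Hence the translation functors and their adjunctions also act on $\Ext_\fu$. Every irreducible module in the principal block of $\fu$ is a summand of some $L_x$.

Lusztig's character formula holds for $U$ (see \cite{ABG}). We use two of its standard consequences:
\begin{enumerate}
\item[(L1)] $\Ext_\fu^i(L_x,L_x)=0$ for odd $i$.
\item[(L2)] If $\theta_sL_x\neq0$, the adjunction maps $L_x\hookrightarrow\theta_sL_x\twoheadrightarrow L_x$ form a complex with semisimple cohomology.
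\end{enumerate}

Let $s_0$ be the affine simple reflection. We put $E=L_{s_0}$ and $T=T_{s_0}=\theta_{s_0}\one$. Then $E$ is the cohomology of $\one\xrightarrow{\iota}T\to\one$, and it is self-dual.

\begin{lem}\label{lem:iota}
Let $T'$ be a negligible tilting module. Every map $\one\to T'$ factors through $\iota$, and $E\otimes T'$ is a negligible tilting module.
\end{lem}

\begin{proof}
For the first claim we may assume $T'=T_\mu^0N$ with $\mu$ on the $s$-wall. By adjunction the map factors through $\one\to\theta_s\one$, and $\theta_s\one=0$ unless $s=s_0$.

In particular the coevaluation $\one\to T'\otimes T'^*$ factors through $\iota$. So $\iota\otimes T'$ is split injective, and dually $T\otimes T'\to T'$ is split surjective. Thus $E\otimes T'$ is a summand of $T\otimes T'$.
\end{proof}

\textit{Semisimplification.} The quotient $\cC/\cN$ is semisimple, and its irreducible objects are the indecomposable objects of $\cC$ of nonzero quantum dimension \cite{EO}. The ideal $\cN$ is the largest proper tensor ideal. We denote by $\cC_0\subset\cC$ the pseudoabelian tensor subcategory generated by the $L_x$. For a group $K$ with a central element $\epsilon$ of square $1$, the category $\Rep(K,\epsilon)$ is $\Rep(K)$ with the Koszul sign rule for the parity given by $\epsilon$.

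\section{A cohomological tensor functor}

By \cite{GK} the ring $R=H^*(\fu,\C)$ is the coordinate ring of the nilpotent cone, with the linear functions in degree $2$. It is a normal Cohen--Macaulay domain. It acts centrally on all groups $\Ext_\fu^*(M,M')$, and these are finitely generated over $R$.

For $M\in D^b(\Rep U)$ put $H(M)=H^*(\fu,M)$. This is a graded $G$-equivariant $R$-module, so it is locally free on the regular orbit $\OO$. Let $F(M)$ be its fibre at $e$. The stabilizer of $e$ in $G\times\Gm$ makes $F(M)$ a graded $\fa$-module. If the weights of $M$ lie in $Q$, the centre of $G$ acts trivially. In that case the $\fa$-invariant vectors of degree $0$ are the $G\times\Gm$-invariant sections of $H(M)$ over $\OO$.

\begin{thm}\label{thm:abg}
a) \cite[Theorem 10.2.3]{ABG} There is an isomorphism $F(L_x)\cong V_x$ of graded $\fa$-modules.

b) \cite{Be} For $x\neq1$ the $R$-module $H(T_x)$ is torsion.
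\end{thm}

For any negligible tilting module $T'$, part b) shows that $\Ext^*_\fu(T',T')=H(T'^*\otimes T')$ is torsion. Hence so is $H(T')$.

Let $\cD\subset D^b(\Rep U)$ be the thick subcategory generated by $\one$ and the negligible tilting modules. It is closed under tensor products and duals. It contains $\Rep_0$, all singular linkage classes, and $\cC_0$.

\begin{prop}\label{prop:F}
For $M,M'\in\cD$ the cup product $H(M)\otimes_RH(M')\to H(M\otimes M')$ is an isomorphism over $\OO$. Hence $F$ is a braided tensor functor from $\cD$ to graded $\fa$-modules with the Koszul sign rule. The superdimension of $F(M)$ is the quantum dimension of $M$.
\end{prop}

\begin{proof}
Over $\OO$ both sides are cohomological in each variable, so it is enough to consider generators. If one of the two objects is $\one$ the claim is clear. If both are negligible tilting modules, both sides vanish. The cup product is associative, $G$-equivariant, and graded commutative with respect to the braiding. The two dimensions are additive on triangles and agree on generators, and every object of $\cD$ is a bounded complex of sums of generators.
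\end{proof}

\section{Weights}\label{sec:weights}

\subsection{Factorizable sheaves}

Let $\cO$ be the category of finite-dimensional $X$-graded $\fu$-modules. Let $Z(\lambda)$ be the baby Verma module of highest weight $\lambda$ and $Z'(\lambda)$ its contragredient dual. The module $Z'(\lambda)$ is a Verma module for the opposite Borel subalgebra. A module has a $Z$-filtration if and only if it is free over $\fu^-$, and a $Z'$-filtration if and only if it is free over $\fu^+$. The algebra $\fu$ is symmetric, and projective modules have both filtrations.

We need the following results of Bezrukavnikov, Finkelberg and Schechtman \cite{BFS}. For a sum $\alpha$ of simple roots, $\mathbb A^\alpha\subset\mathbb P^\alpha$ are the spaces of effective divisors of degree $\alpha$ on $\mathbb A^1\subset\mathbb P^1$, coloured by the simple roots.

\begin{enumerate}
\item[(F1)] (Part III) The category $\cO$ is equivalent to the category of finite factorizable sheaves. An object with weights $\le\mu$ corresponds to a family of perverse sheaves on the spaces $\mathbb A^\alpha$, together with factorization isomorphisms. On the locus where exactly $\mu-\lambda$ points lie at the origin there is an IC sheaf of a rank one local system of finite order. Its $!$-extension, intermediate extension and $*$-extension correspond to $Z(\lambda)$, its irreducible quotient, and $Z'(\lambda)$. A shift of the grading by $\ell X$ only changes the label $\mu$.

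\item[(F2)] (Part IV, \S3) Let $M$ be a tensor product of irreducible objects of $\cO$. Place the duals of its factors at distinct points $z_i\in\mathbb A^1$ and an object $N$ at $\infty$. They glue to a perverse sheaf on $\mathbb P^\alpha$, which is an exact functor of $N$. Here $\alpha$ is the sum of the labels minus $2(\ell-1)\rho$. Denote the hypercohomology of this sheaf by $\Phi^i(N)$, and put $\Phi^i(N)=0$ if $\alpha\notin Q$.

\item[(F3)] (Part IV, Theorem 8.11) The $\Phi^i(N)$ are the semi-infinite Tor groups of $\one$ and $M^*\otimes N$. We only use the case of a projective $N=P$, where this gives a natural isomorphism $\Phi^0(P)\cong\Hom_\cO(P,M)^*$.
\end{enumerate}

In \cite{BFS} factorization is formulated with small discs. We use the equivalent algebraic formulation of \cite{Ga} and \cite[\S29]{GL}. There the sheaves are twisted by roots of line bundles, the factorization isomorphisms live on the Zariski open sets of disjoint divisors, and gluing is \'etale descent. All our sheaves are iterated extensions of IC sheaves of local systems of finite order. By \cite[6.1]{BBD} we may therefore regard them as \'etale sheaves over $\overline\Q$, with coefficients in $\overline\Q_p\cong\C$.

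Take $z_i\in\Z$. The spaces, twists and local systems are then defined over a number field, whose Galois group acts on $\cO$ by transport of structure. This action fixes the irreducible objects, commutes with the shifts by $\ell X$, and is compatible with the functors $\Phi^i$.

Let $\sigma$ be a geometric Frobenius element at a prime which does not divide $6\ell p$ and at which the $z_i$ remain distinct. At this prime the ordered configuration spaces have normal crossing compactifications with good reduction, and the local systems are tame. So the weight estimates of \cite[\S5]{BBD} apply for all $\alpha$. To avoid confusion with $X$ we speak of \emph{$\sigma$-weights}. We normalize all IC sheaves to have $\sigma$-weight $0$.

\subsection{Gradings}

\begin{lem}\label{lem:dev}
For $N,N'\in\cO$ the space $\Ext^i(N,N')$ has a natural filtration whose layers are subquotients of the spaces $\Ext^j(N,Z'(\lambda))\otimes\Ext^{i-j}(Z(\lambda),N')$. The same holds with $Z$ and $Z'$ interchanged.
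\end{lem}

\begin{proof}
List the weights which lie below a weight of $N$ as $\lambda_0,\lambda_1,\dots$, by decreasing height. Starting from $N_0=N$, remove them one at a time by the triangles
\[ Z(\lambda_k)\otimes\mathrm{RHom}(N,Z'(\lambda_k))^*\longrightarrow N_k\longrightarrow N_{k+1}. \]
The complexes $N_k$ lie in degrees $\le0$, and their weights tend to $-\infty$. An injective resolution of $N'$ has finite-dimensional terms, so $\Ext^i(N_k,N')=0$ for $k\gg0$. The second statement is the first one for the opposite Borel subalgebra.
\end{proof}

\begin{lem}\label{lem:pure}
For irreducible $L,L'\in\cO$ the space $\Ext^i(L,L')$ is pure of $\sigma$-weight $i$.
\end{lem}

\begin{proof}
The groups $\Ext^i(Z(\lambda),N)$ are the cohomology groups of the costalk of $N$ at the origin of $\mathbb A^{\mu-\lambda}$. Indeed both are $\delta$-functors, there is a natural map between them in degree $0$, and they agree on every $Z'(\nu)$, hence on injective objects.

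The origin is the attracting fixed point of the scaling action, so the costalk of an IC sheaf there is pure. Thus $\Ext^i(Z(\lambda),L')$ is pure of $\sigma$-weight $i$. Dually so is $\Ext^i(L,Z'(\lambda))$. Now apply Lemma \ref{lem:dev}.
\end{proof}

Let $A$ be the basic algebra of a block of $\fu$. Since $\sigma$ commutes with the shifts, it acts on $A$ and commutes with $\TT$. The $\sigma$-weights define a grading of $A$. By Lemma \ref{lem:pure} this grading is Koszul, with generators of $\sigma$-weight $-1$ \cite[2.1.3]{BGS}. We write $\langle k\rangle$ for raising all $\sigma$-weights by $k$.

The socles of the indecomposable summands of $A$ all have the same $\sigma$-weight $-d$. To see this, let $t$ be a symmetrizing form and let $0\ne a\in e_iAe_j$ be homogeneous. Choose a homogeneous $b\in e_jAe_i$ such that $ab$ spans the socle of $e_iA$. Then $t(ba)=t(ab)\ne0$, so the socle of $e_jA$ lies at least as deep as that of $e_iA$. The claim follows by symmetry and connectedness. In particular $t$ may be chosen homogeneous, and for graded projective $P$ we get
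\begin{equation}\label{eq:nak}
\Hom(P,M)^*\cong\Hom(M,P\langle d\rangle).
\end{equation}

The projective cover of $Z'(\lambda)$ contains $Z(\lambda)$ and has a one-dimensional $\lambda$-weight space. The modules $Z(\lambda)$ and $Z'(\lambda)$ have irreducible head and socle, and they have the same Loewy length $n+1$. Hence $d=2n$. We put
\[ Y(\lambda)=Z'(\lambda)\langle-n\rangle,\qquad Y'(\lambda)=Z(\lambda)\langle n\rangle . \]
These are the standard and costandard modules for the opposite Borel subalgebra, normalized so that the head of $Y(\lambda)$ and the socle of $Y'(\lambda)$ have $\sigma$-weight $0$.

\subsection{Tensor products of irreducible modules}

In the rest of this section $A$ belongs to the principal block, and we tacitly project modules to this block.

\begin{dfn}
A graded $A$-module $M$ is \emph{admissible} if $\Ext_A^i(Y(\lambda),M)$ and $\Ext_A^i(M,Y'(\lambda))$ have $\sigma$-weights $\le i$ for all $i$ and $\lambda$.
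\end{dfn}

By Lemma \ref{lem:dev}, two admissible $\TT$-equivariant modules satisfy
\begin{equation}\label{eq:ineq}
\Ext_\fu^i(M,M')\text{ has $\sigma$-weights }\le i .
\end{equation}

\begin{prop}\label{prop:adm}
The tensor product $M$ of (F2) has an admissible grading.
\end{prop}

\begin{proof}
By (F1) and (F2) there is, for each $\lambda$, a pure IC sheaf $\mathcal I$ of $\sigma$-weight $0$ on an affine space $\mathbb A^\beta$ such that
\[ \Phi^i(Z(\lambda))=H_c^i(\mathbb A^\beta,\mathcal I),\qquad\Phi^i(Z'(\lambda))=H^i(\mathbb A^\beta,\mathcal I). \]
The first group vanishes for $i<0$ and has $\sigma$-weights $\le i$. The second vanishes for $i>0$ and has $\sigma$-weights $\ge i$. In particular $\Phi^i$ vanishes on projective modules for $i\ne0$.

By (F3), $\sigma$ acts on the functor $P\mapsto\Hom(P,M)$ on projective modules. This gives an isomorphism $\sigma M\cong M$, hence a grading of $M$ for which the isomorphism in (F3) is homogeneous.

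The syzygies of $Z'(\lambda)$ have $Z'$-filtrations, so $\Phi^i$ vanishes on them for $i>0$. Dimension shifting along a projective resolution therefore gives
\[ \Phi^{-i}(Z'(\lambda))=\Ext^i(Z'(\lambda),M)^*. \]
In the same way an injective resolution of $Z(\lambda)$ and \eqref{eq:nak} give
\[ \Phi^i(Z(\lambda))=\Ext^i(M,Z(\lambda)\langle2n\rangle). \]
So both Ext groups have $\sigma$-weights $\le i$. This says that $M\langle-n\rangle$ is admissible.
\end{proof}

A single $\sigma$ serves for any finite number of tensor products. The indecomposable graded summands of a graded module are indecomposable, and they inherit admissibility. So any finite set of objects of $\cC$ can be graded admissibly over $A$.

We now pass to $U$. The indecomposable projective $\fu$-modules lift to $U$ \cite{APW}. Hence $G$ acts on $A$, and a $U$-module in the principal block of $\fu$ is the same as a $G$-equivariant $A$-module.

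\begin{lem}\label{lem:equiv}
There is a $G$-invariant Koszul grading of $A$ for which every object of $\cC\cap\Rep_0$ has a $G$-invariant admissible grading.
\end{lem}

\begin{proof}
Let $\Gamma\subset\mathrm{Aut}(A)$ be the closed subgroup fixing the isomorphism class of every $A$-module which comes from $\cC$. It contains the image of $G$. By noetherianity it is the stabilizer of finitely many of these modules. So we can choose $\sigma$ such that the cocharacter $\chi$ of the grading lies in $\Gamma$.

Let $\Gamma_u\subset\Gamma$ be the unipotent normal subgroup acting trivially on the layers of the radical filtration of $A$. Then $\chi$ is central modulo $\Gamma_u$. Choose a Levi subgroup of $\Gamma_u\cdot G\cdot\chi(\Gm)$ containing the image of $G$. It yields a cocharacter $\chi'$ which commutes with $G$ and equals $\chi$ modulo $\Gamma_u$. By the conjugacy of maximal tori in $\Gamma_u\cdot\TT\cdot\chi(\Gm)$ we have $\chi'=\gamma\chi\gamma^{-1}$, where $\gamma\in\Gamma_u$ commutes with $\TT$.

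Twisting by $\gamma$ fixes the irreducible objects of $\cO$, hence all $Y(\lambda)$ and $Y'(\lambda)$. It also fixes the modules coming from $\cC$. So such a module has an admissible grading for $\chi'$ as soon as it has one for $\chi$. The cocharacter of any other $\sigma$ as above is conjugate to $\chi'$ in the same way. Thus every object of $\cC$ has an admissible grading for $\chi'$. From now on $\sigma$-weights refer to $\chi'$.

Let $M\in\cC\cap\Rep_0$, and let $M_j$ be its distinct indecomposable summands over $A$. The connected group $G\times\Gm$ fixes the class of $M_j$, and $\mathrm{Aut}_A(M_j)$ is unipotent modulo scalars. By the Levi decomposition, and since $G$ is simply connected, $G\times\Gm$ acts on $M_j$. Gradings of an indecomposable module are unique up to isomorphism and shift, so we may assume that this grading is admissible.

Let $N_j$ be a $G$-stable complement to the radical in $\Hom_A(M_j,M)$. Evaluation is an equivariant isomorphism $\bigoplus M_j\otimes N_j\to M$. We place $N_j$ in $\sigma$-weight $0$.
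\end{proof}

\subsection{Linear complexes}

Give each $T_x$ an invariant admissible grading. Its lowest weight has multiplicity one. It yields homogeneous maps $Y(\lambda)\to T_x\to Y'(\lambda)$, for the appropriate $\lambda$, with nonzero composite. Both maps have $\sigma$-weight $\le0$, and the composite has $\sigma$-weight $0$. Hence the composition factor $L_x$ of $T_x$ has $\sigma$-weight $0$.

By Lemma \ref{lem:pure} our grading is Koszul on each finite truncation of $\Rep_0$. Up to an automorphism fixing the irreducible objects, it is therefore the grading defined by mixed sheaves on $\Gr$ \cite[2.5.2]{BGS}, \cite{ABG}. For the latter it is known that the category of tilting modules, normalized as above, is positively graded (\cite{Yu}; see also \cite{Be}). This means:
\begin{enumerate}
\item[(P)] $\Hom_U(T_x,T_y)$ has $\sigma$-weights $\le0$, and its part of $\sigma$-weight $0$ is $\delta_{xy}\,\C\cdot\mathrm{id}$.
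\end{enumerate}
The map $\iota$ has $\sigma$-weight $-1$. By Lemma \ref{lem:iota} and (P), its multiples are the only maps $\one\to T_y$ of $\sigma$-weight $-1$.

A bounded complex $K$ of graded tilting modules is \emph{linear} if $K^j$ is a sum of modules $T_x\langle j\rangle$ for every $j$.

\begin{thm}\label{thm:linear}
If $M\in\Rep_0$ has a $G$-invariant admissible grading, its minimal tilting complex is linear. This applies to every object of $\cC\cap\Rep_0$.
\end{thm}

\begin{proof}
Let $K$ be the minimal complex. Among its summands $T_x\langle k\rangle\subset K^j$ with $k-j$ maximal, choose one with $j$ maximal. By (P) and minimality the differential vanishes on it. Its inclusion is then a chain map which is not null-homotopic, so $\Ext_U^j(T_x,M)$ has a nonzero element of $\sigma$-weight $k$. Since $\Ext_U=(\Ext_\fu)^G$, \eqref{eq:ineq} gives $k\le j$.

Dually choose $k-j$ minimal and then $j$ minimal. The projection is a nonzero element of $\Ext_U^{-j}(M,T_x)$ of $\sigma$-weight $-k$. So $k\ge j$.
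\end{proof}

\section{The subregular orbit}\label{sec:subreg}

Let $\fp\subset R$ be the ideal of the complement of $\OO$. It is a prime of height two. In this section we prove the following statement.

\begin{prop}\label{prop:subreg}
If $M$ is a tensor product of modules $L_x$, then $H(M)_\fp/\tors$ is a reflexive $R_\fp$-module.
\end{prop}

The picture behind the proof is the McKay correspondence, as in the work of Ostrik and Utiralova \cite{OU}. Locally, $E$ behaves like the two-dimensional representation of a finite subgroup of $SL(2)$. We will not need to make this precise.

\subsection{The local category}

Let $\hat R$ be the completion of $R_\fp$, a normal local domain of dimension two. Its punctured spectrum $\Sigma$ maps to $\OO$. A nonzero finitely generated $\hat R$-module is reflexive if and only if it has depth two. The reflexive hull $B^{**}$ of a torsion-free module $B$ is its module of sections over $\Sigma$.

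Let $\hat\cD$ be the pseudoabelian envelope of the category with the objects of $\cD$ and the morphisms $\Ext^{even}_\fu(M,M')\otimes_R\hat R$. It is a rigid monoidal Krull--Schmidt category. The module $H(M)\otimes_R\hat R$ defines a $\Z/2\Z$-graded vector bundle $\cV(M)$ on $\Sigma$. By Proposition \ref{prop:F}, $\cV$ is a tensor functor on $\hat\cD$.

Choose finitely many $L_x$, among them $\one$, which together contain all irreducible modules in the principal block of $\fu$. Let $\LL$ be the sum of these $L_x$ and their shifts $L_x[1]$. Put
\[ \Lambda=\End_{\hat\cD}(\LL),\qquad\hh(M)=\Hom_{\hat\cD}(\LL,M). \]
Over $\Sigma$ the module $\hh(M)$ is the bundle of even maps $\cV(\LL)\to\cV(M)$. So its torsion has finite length. Let $\cS\subset\hat\cD$ consist of the summands of finite sums of copies of $\LL$. It is closed under duals and shifts, and $\hh$ identifies it with the finitely generated projective $\Lambda$-modules.

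\begin{lem}\label{lem:hom}
a) The ring $\Lambda$ is reflexive over $\hat R$. Every finitely generated $\Lambda$-module which is reflexive over $\hat R$ is projective.

b) For singular $\mu$ the ring $\Lambda_\mu=\End_{\hat\cD}(T_0^\mu\LL)$ is semisimple.
\end{lem}

\begin{proof}
Let $A$ be any block of $\fu$, and let $A^!$ be the Ext algebra of its irreducible modules. Since $A$ is Koszul with socle in $\sigma$-weight $-d$, the algebra $A^!$ has global dimension $d$. Koszul duality takes irreducible modules to projective ones and injective modules to irreducible ones. The injective $A$-modules are projective, so $\Ext^i_{A^!}(A^!_0,A^!)=0$ for $i\ne d$. Hence the local cohomology of $A^!$ at the origin is concentrated in degree $d$. Thus $A^!$ is a Cohen--Macaulay $R$-module of dimension $d$.

Suppose that a localization of $A^!$, or its completion, has Krull dimension $c$ and global dimension $\le c$. Then its modules of depth $c$ are projective, because dividing by a regular sequence of length $c$ raises the projective dimension by $c$. This applies at the closed points of the support.

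Now let $c=\dim A^!_\fp$. The $c$-th syzygy of a finitely generated $A^!$-module is maximal Cohen--Macaulay at $\fp$, hence at a general closed point of $V(\fp)$. So it is projective at $\fp$. Therefore $A^!_\fp$ and its completion have global dimension $\le c$, and the previous paragraph applies to them.

For the principal block $c=2$. For a singular block $A^!$ is torsion, so $A^!_\fp$ is zero or has $c=0$, and it is semisimple. Finally, passing to even morphisms and adding shifts replaces $A^!$ by $A^!\rtimes\Z/2\Z$ up to Morita equivalence. This preserves the properties in question.
\end{proof}

\begin{lem}\label{lem:ss}
a) Let $L=L_x$ with $\theta_sL\ne0$, and put $N=\theta_sL/L$. The projection $N\to L$ is a torsion element of $\Hom_{\hat\cD}(N,L)$.

b) If $T'$ is a negligible tilting module with weights in $Q$, the $\Lambda$-modules $\hh(T'[i])$ are semisimple.
\end{lem}

\begin{proof}
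a) By (L1), $\Hom_{\hat\cD}(N,L)$ embeds into $\Hom_{\hat\cD}(\theta_sL,L)$. This module is torsion by adjunction.

b) By (L2) the kernel $N'$ of $N\to L$ lies in $\cS$. The modules $\hh(L[i])$ are torsion-free, so a) gives an exact sequence
\[ 0\to\hh(L[-1])\to\hh(N')\to\hh(N)\to0 . \]
Its first two terms have depth two, so $\hh(N)$ has no submodule of finite length. As $\hh(\theta_sL)$ has finite length, its map to $\hh(N)$ is zero. Thus $\hh(L)\to\hh(\theta_sL)$ is surjective.

By adjunction this says that $\Lambda\to\Lambda_\mu$ is surjective, for $\mu$ on the $s$-wall. We may assume that $T'$ is a summand of some $\theta_sT_y$. Then $\Lambda$ acts on $\hh(T'[i])$ through $\Lambda_\mu$, which is semisimple by Lemma \ref{lem:hom}.
\end{proof}

\subsection{Tensoring with $E$}

Put $\nabla=T/\one$. We have triangles
\begin{equation}\label{eq:tri}
\one\to T\to\nabla\to\one[1],\qquad\one[-1]\to E\to\nabla\to\one .
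\end{equation}
Over $\OO$ they exhibit $H(E)$ as an extension of the structure sheaf by itself. Let $\eta$ be its class.

\begin{lem}\label{lem:eta}
The pullback of this extension to $\Sigma$ does not split, even after tensoring with a nonzero vector bundle.
\end{lem}

\begin{proof}
A splitting over $\OO$ could be averaged over $G$. This is impossible, since $e$ acts nontrivially on $F(E)=H^*(\mathbb P^1)$. So $\eta$ is a nonzero element of $H^1(\OO,\mathcal O_\OO)=H^2_\fp(R)$. As $R$ is Cohen--Macaulay, this module embeds into $H^2_\fp(R_\fp)=H^1(\Sigma,\mathcal O_\Sigma)$. After tensoring with a bundle of rank $r$ the extension class has trace $r\eta\ne0$.
\end{proof}

The next argument is modelled on the result of Auslander and Carlson \cite{AC} on tensor products of almost split sequences. Call an indecomposable $S\in\cS$ \emph{good} if it is a summand of some $E^{\otimes k}[i]$.

\begin{lem}\label{lem:mckay}
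Let $S$ be good. Then $E\otimes S\cong S_1\oplus S_2$ with $S_1\in\cS$ and $\cV(S_2)=0$, and $\rad\hh(S[1])$ is a quotient of $\hh(S_1)$. Moreover $\iota\otimes S\ne0$ in $\hat\cD$.
\end{lem}

\begin{proof}
By Lemmas \ref{lem:iota} and \ref{lem:ss} the module $\hh(T\otimes S[1])$ is semisimple. So the kernel $J$ of $\hh(S[1])\to\hh(T\otimes S[1])$ contains the radical. The first triangle in \eqref{eq:tri} gives $\hh(\nabla\otimes S)/\tors=J$. The map $\nabla\to\one$ is torsion by Lemma \ref{lem:ss}, so the second triangle gives an exact sequence
\[ 0\to\hh(S[-1])\to\hh(E\otimes S)\to\hh(\nabla\otimes S)\to0 . \]
Its first term has depth two, so the torsion of the last term lifts to the middle term. With $B=\hh(E\otimes S)/\tors$ we obtain exact sequences
\[ 0\to\hh(S[-1])\to B\to J\to0,\qquad0\to\hh(S[-1])\to B^{**}\to\hh(S[1]). \]

If the last map were surjective it would split, since $\hh(S[1])$ is projective. This contradicts Lemma \ref{lem:eta}. So its image lies in the unique maximal submodule $\rad\hh(S[1])$. It follows that $J=\rad\hh(S[1])$ and $B=B^{**}$. In particular $\iota\otimes S\neq0$.

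By Lemma \ref{lem:hom} the module $B$ is projective, say $B=\hh(S_1)$. A section of $\hh(E\otimes S)\to B$ gives a map $S_1\to E\otimes S$ which becomes an isomorphism under $\cV$. The dual $S^*$ is also good. Applying the same argument to it and dualizing, we get a map $E\otimes S\to S_1'$ with $S_1'\in\cS$ and the same property. The composite $S_1\to S_1'$ is an isomorphism over $\Sigma$, hence an isomorphism by reflexivity. So $S_1$ splits off.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:subreg}]
The indecomposable summands of $S_1$ are again good. By induction on $k$, the layers $\rad^k\hh(S)/\rad^{k+1}\hh(S)$ for good $S$ are therefore sums of heads of modules $\hh(S'')$ with $S''$ good.

Let $S'\in\cS$ be indecomposable. Since $\cV(S')\ne0$, there is a nonzero map $\hh(S')\to\hh(\one\oplus\one[1])$. The radical filtration is separated, so the head of $\hh(S')$ occurs in one of the layers of the target. Hence $S'$ is good.

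Thus every $L_x$, and with it $M$, is a summand in $\hat\cD$ of a sum of objects $E^{\otimes k}[i]$. By Lemma \ref{lem:mckay} and induction, each of these is the sum of an object of $\cS$ and an object killed by $\cV$. So $\hh(M)/\tors$ is reflexive. The module $H(M)\otimes_R\hat R$ is a summand of $\hh(M)$, and $\hat R$ is faithfully flat over $R_\fp$.
\end{proof}

\section{Fullness}

For a complex $K$ of graded modules in $\Rep_0$, let $H_p(K)$ be the sum over $j$ of the parts of $H^j(\fu,K)$ of $\sigma$-weight $j-p$. By Lemma \ref{lem:pure} we have $H(\one)=H_0(\one)$. So $H(K)=\bigoplus_pH_p(K)$ is a decomposition of equivariant $R$-modules. A short exact sequence of complexes gives a long exact sequence whose connecting maps go from $H_p$ to $H_{p+1}$.

\begin{lem}\label{lem:H0}
Let $K$ be linear. Then $H_p(K)$ is zero for $p<0$, torsion-free for $p=0$ and torsion for $p>0$. The dimension of $F(K)$ in degree $j$ is the multiplicity of $\one\langle j\rangle$ in $K^j$.
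\end{lem}

\begin{proof}
The complex $K$ is an iterated extension of complexes $T_x\langle j\rangle[-j]$. So the statements for $p\ne0$ follow from \eqref{eq:ineq} and Theorem \ref{thm:abg}. Consequently $F$ is exact on linear complexes, which gives the last claim.

Since $H_0$ is left exact on linear complexes, it remains to show that $H_0(T_x)=0$ for $x\ne1$. Let $V$ be a $G$-module with weights in $Q$, placed in $\sigma$-weight $0$. The module $T_x\otimes V^{[1]}$ is admissible, so its minimal tilting complex is linear. It is killed by $F$, so no $\one\langle j\rangle$ occurs in this complex. By (P) the complex receives no nonzero graded map from $\one\langle j\rangle[-j]$. Thus $(H_0(T_x)\otimes V)^G=0$ for all $V$.
\end{proof}

\begin{thm}\label{thm:full}
The functor $F$ from $\cC_0$ to graded $\fa$-modules is full.
\end{thm}

\begin{proof}
Let $M$ be a tensor product of modules $L_x$, and let $v\in F(M)$ be $\fa$-invariant of degree $0$. By rigidity it suffices to lift $v$ to a map $\one\to M$.

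By Theorem \ref{thm:linear} the principal component of $M$ is represented by a linear complex $K$. Let $\one\otimes\Psi$ be the trivial isotypic summand of $K^0$. Consider the linear subcomplex
\[ K'=(\one\otimes\Psi\xrightarrow{\ \partial\ }K^1\to K^2\to\cdots). \]
By Lemma \ref{lem:H0}, $F(K')$ is the part of $F(K)$ in degrees $\ge0$. So $v$ is an invariant section of $H_0(K')$ over $\OO$.

The module $H_0(K)_\fp=H(M)_\fp/\tors$ is reflexive by Proposition \ref{prop:subreg}. Hence $v\in H_0(K)_\fp$. Its image in the torsion-free module $H_0(K/K')_\fp$ vanishes generically, so it is zero. Thus $v\in H_0(K')_\fp$.

The image of $v$ in $H_0(\one\otimes\Psi)_\fp=R_\fp\otimes\Psi$ is $G$-invariant, so it equals $1\otimes\bar v$ for some $\bar v\in\Psi$. It is killed by the connecting map. Therefore $\partial\bar v:\one\to K^1$ is zero in $H(K^1)_\fp$.

Since $K$ is linear, the components of $\partial\bar v$ are maps $\one\to T_y$ of $\sigma$-weight $-1$. So they are multiples of $\iota$. But $\iota\ne0$ in $H(T)_\fp$, by Lemma \ref{lem:mckay} for $S=\one$. Hence $\partial\bar v=0$, and $\bar v$ defines a map $\one\to K'$. Its image under $F$ differs from $v$ by an element of degree $0$ of $F(K^{\ge1})$, and such an element is zero.
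\end{proof}

\section{Determination of the semisimplification}

\subsection{The group $\Gi$}

We first recall Gruber's linkage principle \cite{Gr1} in the form we need.

\begin{lem}\label{lem:link}
Let $\lambda\in C$ and let $M\in\cD$ be a module. The components of $L(\lambda)\otimes M$ outside $\Rep_\lambda$ are represented by complexes of negligible tilting modules. For $M=L_x$ the component in $\Rep_\lambda$ is $L(x\cdot\lambda)$.
\end{lem}

\begin{proof}
Tensor a minimal tilting complex of $M$ with $L(\lambda)$. The only non-negligible indecomposable terms of the result are copies of $L(\lambda)$. The second statement is the translation principle.
\end{proof}

\begin{prop}\label{prop:group}
The group $\Gi$ is semisimple and $\epsilon$ is central. The $V_x$ form a faithful family of irreducible representations of $\Gi$. Restriction from $\Rep(\Gi,\epsilon)$ to graded $\fa$-modules is fully faithful.
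\end{prop}

\begin{proof}
We show first that $V_x$ is irreducible under $\fa$ and $f$, arguing as in \cite[\S1]{LL}. The Hodge structure of $V_x$ is of Tate type. The Hodge--Riemann relations \cite{Sa} give a positive definite Hermitian form $\langle a,*\bar b\rangle$, where $\langle\ ,\ \rangle$ is the intersection pairing and $*$ lies in the associative algebra generated by $e$ and $f$. Cohomology classes are self-adjoint for the intersection pairing, and so is $f$. The associative algebra generated by $\fa$ and $f$ is therefore closed under Hermitian adjoints, hence semisimple. Its commutant consists of graded $\fa$-linear maps, so it is $\C$ by Theorem \ref{thm:full}.

The Lie algebra $\g$ is generated by $\fa$ and $f$. So $\g^{irr}$ has a faithful semisimple representation and is reductive. Its generators are eigenvectors of $\mathrm{ad}\,\mathbf h$ with nonzero eigenvalues, so it is semisimple.

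Now write $x\cdot0=y\cdot\lambda+\ell\mu$ with $y$ restricted, $\lambda\in C$ and $\mu$ dominant. The weight $\lambda$ lies in the orbit of $0$ under the extended affine Weyl group, so $L(\lambda)$ has quantum dimension $\pm1$. Let $V(\mu)$ be the irreducible $G$-module of highest weight $\mu$. By the tensor product theorem $L(\lambda)\otimes V(\mu)^{[1]}$ is some $L_z$, and $V_z=F(L(\lambda))\otimes V(\mu)$.

The space $V_z$ lives in degrees of a single parity, so $F(L(\lambda))$ is one-dimensional by Proposition \ref{prop:F}. It has degree $0$ because the gradings of $V_z$ and $V(\mu)$ are symmetric. Lemma \ref{lem:link} then gives
\[ V_x\cong F(L_y\otimes L_z)\cong V_y\otimes V(\mu). \]
So $V_x$ is a representation of $\Gi$. Every $V(\mu)$ occurs as some $V_z$, hence the family is faithful. The element $\epsilon$ acts on each $V_x$ by a scalar, so it is central.

Finally, a linear map between representations which commutes with $e$ and $\mathbf h$ also commutes with $f$. This proves the last claim.
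\end{proof}

\begin{thm}\label{thm:main}
There is an equivalence of braided tensor categories
\[ \cC/\cN\simeq\Ver\boxtimes\Rep(\Gi,\epsilon). \]
It sends $L(x\cdot\lambda)$ to $L(\lambda)\boxtimes V_x$ for $\lambda\in C$, and all other irreducible modules to zero.
\end{thm}

\begin{proof}
By Theorem \ref{thm:full} and Proposition \ref{prop:group}, $F$ is a full braided tensor functor $\cC_0\to\Rep(\Gi,\epsilon)$. It is essentially surjective, because the $V_x$ generate the target and idempotents lift. Its kernel is a proper tensor ideal, so it lies in $\cN$. The image of $\cN$ is a proper tensor ideal of a semisimple category, so it is zero. Hence $\cC_0/\cN\simeq\Rep(\Gi,\epsilon)$.

The tensor product defines a tensor functor $\Ver\boxtimes\,\cC_0/\cN\to\cC/\cN$. For $0\ne\lambda\in C$ the module $L(\lambda)$ does not lie in $\cD$. So the two factors have no common irreducible object other than $\one$, and by rigidity the functor is fully faithful.

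If a module is represented by a complex of negligible tilting modules, then all its summands have dimension zero. So the singular irreducible modules vanish in $\cC/\cN$, and $L(\lambda)\otimes L_x\cong L(x\cdot\lambda)$ there by Lemma \ref{lem:link}. Hence the functor is essentially surjective.

The ribbon twist has a single eigenvalue on each $\Rep_\lambda$. By Lemma \ref{lem:link} the twist of $L(\lambda)\otimes M$ in $\cC/\cN$, for $M\in\cC_0$, is thus the product of the twists of the factors. So the two factors centralize each other, and the equivalence is braided.
\end{proof}

\begin{cor}\label{cor}
a) The non-negligible indecomposable summands of tensor products of irreducible $U$-modules are parametrized by the pairs consisting of a weight in $C$ and a dominant weight of $\Gi$.

b) For $\lambda_i,\nu\in C$ the multiplicity of $L(z\cdot\nu)$ as a direct summand of $\bigotimes_iL(x_i\cdot\lambda_i)$ is
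\[ N_{\lambda_1,\dots,\lambda_r}^\nu\cdot\dim\Hom^0_{H^*(\Gr)}\Big(IH^*(\Gr_z),\ \bigotimes_iIH^*(\Gr_{x_i})\Big). \]
Here $N$ is the Verlinde coefficient and $\Hom^0$ denotes maps of degree $0$. The second factor does not depend on $\ell$.

c) Every tensor subcategory of $\cC/\cN$ with finitely many irreducible objects lies in $\Ver$, and so does every invertible object.
\end{cor}

\begin{proof}
Parts a) and b) restate the theorem. For c), a connected semisimple group has no nontrivial finite quotient and no nontrivial character.
\end{proof}

\subsection{The special linear case}

\begin{bsp}
Let $\g=\mathfrak{sl}_n$. For $0<k<m\le n$ the Grassmannian of $k$-planes in $\C^m$ is a Schubert variety in $\Gr$. It consists of the lattices between two members of the standard lattice chain. The algebra $\fa$ acts on its cohomology through the Chern character of the tautological bundle.

For $k=1$ we get all positive powers of the hyperplane class on $\C^m=H^*(\mathbb P^{m-1})$. Together with $f$ they generate $\mathfrak{sl}_m$. So $\Gi$ surjects onto $SL(2)\times\dots\times SL(n)$. For general $k$ the cohomology is $\Lambda^k(\C^m)$ as a graded $\fa$-module. The corresponding irreducible $U$-module is therefore a direct summand of the $k$-th tensor power of the one attached to $\mathbb P^{m-1}$, with multiplicity one.

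For $n\le3$ the only restricted alcoves are $1$ and, if $n=3$, $s_0$. Hence $\Gi=SL(2)$ for $\mathfrak{sl}_2$ and $\Gi=SL(3)\times SL(2)$ for $\mathfrak{sl}_3$.
\end{bsp}

\begin{prop}
For $\g=\mathfrak{sl}_4$ we have $\Gi=SL(4)\times SL(3)\times SL(2)\times Sp(6)\times SO(11)$.
\end{prop}

\begin{proof}
There are six restricted alcoves. The first four give a point, $\mathbb P^1$, $\mathbb P^2$ and the dual plane, which are covered by the example. The other two are $y=s_0s_1s_3$ and $y'=ys_2$.

The variety $\Gr_y$ is the three-dimensional quadric cone in the Grassmannian of planes in $\C^4$. So $V_y$ has graded dimensions $1,2,2,1$. Convolution of its IC sheaf with the projective line of $s_2$ gives the IC sheaf of $\Gr_{y'}$ plus one skyscraper sheaf at the vertex. So $V_{y'}$ has graded dimensions $1,3,3,3,1$.

Both $L_y$ and $L_{y'}$ are self-dual. The invariant form is nondegenerate on the largest $\mathfrak{sl}_2$-constituent, so $V_y$ is symplectic and $V_{y'}$ is orthogonal.

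The proper connected irreducible subgroups of $Sp(6)$ are $SL(2)$ and $SL(2)\times SO(3)$. On their Lie algebras the eigenvalues of $\mathrm{ad}\,\mathbf h$ are at most $2$. But the third component of the Chern character has degree $6$, and it is nonzero on the quadric cone. So the image of $\Gi$ in $GL(V_y)$ is $Sp(6)$.

The only proper connected irreducible subgroup of $SO(11)$ has type $A_1$, and it is excluded by the graded dimensions of $V_{y'}$. The five simple Lie algebras we have found are pairwise non-isomorphic, so $\Gi$ is the full product.
\end{proof}

\end{document}
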